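\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\term}[1]{\emph{\textbf{#1}}}

\begin{document}

\title[Smooth torus maps with strictly convex rotation sets]{Constructing smooth torus maps with strictly convex rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{rotation set, torus diffeomorphism, extreme point}

\begin{abstract}
We construct a $C^\infty$ diffeomorphism of the two-torus, isotopic to the identity, whose rotation set is strictly convex. More generally, we realize every infinite closed subset of the circle, up to homeomorphism, as the set of extreme points of the rotation set of a $C^\infty$ diffeomorphism.
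\end{abstract}

\maketitle

\section{Introduction}

It has been a basic problem of rotation theory, since the work of Misiurewicz and Ziemian \cite{MZ1}, to decide which subsets of the plane are rotation sets of torus maps. Such a set must be compact and convex, so the problem is about its extreme points.

\begin{defn*}
Let $F:\R^2\to\R^2$ be a lift of a homeomorphism of $\T^2$ isotopic to the identity. The \term{rotation set} $\rho(F)$ consists of all limits of sequences $(F^{n_i}(p_i)-p_i)/n_i$ with $p_i\in\R^2$ and $n_i\to\infty$. A compact convex set is \term{strictly convex} if it has interior and all its boundary points are extreme.
\end{defn*}

\begin{thm}[Misiurewicz--Ziemian \cite{MZ1,MZ2}]\label{MZ}
The set $\rho(F)$ is compact and convex. Suppose that such lifts $F_k$ converge uniformly to $F$. Then a point lying in $\rho(F_k)$ for all large $k$ lies in $\rho(F)$. If $\rho(F)$ has interior, then $\rho(F_k)\to\rho(F)$ in the Hausdorff metric.
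\end{thm}

Le Calvez and Tal showed that some compact convex sets do not occur \cite{LT}. On the side of examples, the closest results are the following.

\begin{thm}[Kwapisz \cite{K1,K2}]
Every convex polygon with rational vertices is the rotation set of a $C^\infty$ diffeomorphism. There is a $C^1$ diffeomorphism whose rotation set has countably infinitely many extreme points.
\end{thm}

\begin{thm}[Boyland--de Carvalho--Hall \cite{BCH}]
There is a homeomorphism whose rotation set has infinitely many rational vertices and one further extreme point, which is totally irrational.
\end{thm}

Kwapisz asked in \cite{K2} whether a $C^\infty$ diffeomorphism can have a rotation set with infinitely many extreme points. Whether uncountably many are possible is recorded as open in \cite{GT}, even for homeomorphisms; see also \cite{PBC}.

The question we address is: how large can the set of extreme points be for a $C^\infty$ diffeomorphism? Can it be the whole boundary?

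Our strategy loosely resembles the construction of pseudo-Anosov maps by Baik, Rafiqi and Wu \cite{BRW}. They thicken a one-dimensional model, described by a non-negative integer matrix, into rectangles. They rescale the rectangles along their axes, and use a one-sidedness condition to fit the pieces together. We work with wedges of three circles in $\T^3$ and two non-negative $3\times3$ matrices. Rescaling along the axes preserves octants, and our one-sided condition says that the positive octant of each thickened wedge lies in a prescribed neighboring octant of every other. This determines the rotation set exactly at every finite stage. To obtain a smooth limit, we combine it with an idea of Berger, Gourmelon and Helfter \cite{BGH}: a sufficiently slow flow can perform any isotopy by means of a small perturbation.

\begin{thm}\label{main}
Let $E$ be an infinite closed subset of the circle, let $K_0\subset\R^2$ be a nonempty compact convex set, and let $\epsilon>0$. There is a $C^\infty$ diffeomorphism of $\T^2$, isotopic to the identity, with a lift $F$ such that
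\begin{itemize}
\item[(i)] $\rho(F)$ has interior and is within Hausdorff distance $\epsilon$ of $K_0$;
\item[(ii)] some homeomorphism from the circle to $\partial\rho(F)$ takes $E$ onto the set of extreme points of $\rho(F)$.
\end{itemize}
In particular, when $E$ is the whole circle, $\rho(F)$ is strictly convex.
\end{thm}

Finite sets with at least three points are realized by rational polygons. Thus smoothness puts no topological restriction on the extreme points of a rotation set with interior. The theorem does not prescribe $\rho(F)$ exactly, so it says nothing about the round disk, and we do not claim that the maps preserve area.

In section 2 we define a model vector field on $\T^3$. In section 3 we give the \emph{stopping} and \emph{one-sided} conditions, which attach a copy of the model to each side of a polygonal rotation set. Section 4 is about slow flows. In section 5 we use a $C^\infty$-small perturbation to replace one side of the polygon by two, keeping both conditions. In section 6 we prove Theorem \ref{main}. Of the results cited above, only Theorem \ref{MZ} is used in the proof.

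\section{Vector field $B$ associated to $M_1$ and $M_2$}

From here on, functions, vector fields and diffeomorphisms are $C^\infty$. We write $X\parallel X'$ if $X$ is a positive function times $X'$.

Give $\T^3=\R^3/\Z^3$ coordinates $(x,y,z)$, and put
\[
a=\partial_x,\qquad m=\partial_y,\qquad c=\partial_z,\qquad b=m-a-c.
\]
Then $(a,b,c)$ is a basis of $\Z^3$, with coordinates $(\xi_1,\xi_2,\xi_3)=(x+y,\,y,\,z+y)$. The \term{octants} of a basis $(a',b',c')$ are the two closed cones spanned by $a',\pm b',c'$. We write $O^\pm$ for those of $(a,b,c)$, and also regard them as constant cone fields on $\T^3$.

The columns of
\[
M_1=\begin{pmatrix}1&2&1\\0&1&1\\0&0&1\end{pmatrix},\qquad
M_2=\begin{pmatrix}0&0&1\\0&1&1\\1&2&1\end{pmatrix},
\]
read in the basis $(a,b,c)$, give two more bases of $\Z^3$:
\[
(a_1,b_1,c_1)=(a,\,m+a-c,\,m),\qquad (a_2,b_2,c_2)=(c,\,m-a+c,\,m).
\]
Their octants $O_i^\pm$ satisfy
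\begin{equation}\label{cones}
O_i^+\subset O^+,\qquad O^-\subset O_i^-,\qquad O_j^+\subset O_i^-\quad(j\ne i).
\end{equation}
The first inclusion holds because $M_i\ge0$. For the others, note that
\[
O_1^-=\{x+z\ge0,\ z\ge0,\ y+z\ge0\}
\]
contains $a,-b,c,b_2,m$, and that exchanging $x$ with $z$ exchanges the two bases.

\begin{defn*}
The \term{rose} of a basis of $\Z^3$ at a point $o\in\T^3$ is the union of the three closed straight loops through $o$ in the directions of the basis.
\end{defn*}

Let $R_*$ be the rose of $(a,b,c)$ at $o_*=(-0.1,\,0.1,\,-0.1)$. Let $R_i$ be the rose of $(a_i,b_i,c_i)$ at $o_i$, where $o_1=(0.52,\,0,\,0.5)$ and $o_2=(0,\,0.5,\,0.04)$. We call $y$ the height. At height $y$, the $b_i$-loops and $c_i$-loops have $(x,z)$-coordinates
\begin{equation}\label{loops}
\begin{array}{lll}
R_1:&(0.52+y,\ 0.5-y),&(0.52,\ 0.5),\\
R_2:&(0.5-y,\ 0.54+y),&(0,\ 0.04).
\end{array}
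\end{equation}
The $a_1$-loop is $\{y=0,\,z=\frac12\}$, and the $a_2$-loop is $\{y=\frac12,\,x=0\}$.

Let $T_a$ and $T_c$ be the subsets of the $(x,z)$-torus traced by the four points \eqref{loops} for $y\in[-\frac14,\frac14]$ and $y\in[\frac14,\frac34]$, respectively. Fix $d=10^{-4}$ and set
\begin{align*}
J_a&=[-d,d],& I_a&=[0.01,0.99],& A&=\{y\in J_a,\ z\in I_a\},\\
J_c&=\tfrac12+J_a,& I_c&=\tfrac12+I_a,& C&=\{y\in J_c,\ x\in I_c\}.
\end{align*}
Let $\Gamma$ be the union of $A$, $C$, $\{(x,z)\in T_a,\ |y|\le\frac14\}$ and $\{(x,z)\in T_c,\ |y-\frac12|\le\frac14\}$. It contains $R_1\cup R_2$.

\begin{lem}\label{position}
We have $R_1\cap R_2=\emptyset$ and $\Gamma\cap R_*=\emptyset$. Moreover, $z\in\operatorname{int}I_a$ on $T_a$, and $x\in\operatorname{int}I_c$ on $T_c$.
\end{lem}

\begin{proof}
On the loops \eqref{loops}, $x+z$ is $0.02$ for $R_1$ and $0.04$ for $R_2$, modulo $1$. At height $0$, $R_2$ has $z\in\{0.54,0.04\}$. At height $\frac12$, $R_1$ has $x\in\{0.02,0.52\}$. So the two roses are disjoint.

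Next, $T_a\subset[0.25,0.79]^2\cup\{(0,0.04)\}$ and $T_c\subset[-0.25,0.27]^2\cup\{(0.52,0.5)\}$. This gives the last assertion. The $a$-loop and $c$-loop of $R_*$ have height $0.1$ and have $z=0.9$ or $x=0.9$, so they miss $\Gamma$. The $b$-loop is $\{x=z=-y\}$, which misses $A$ and $C$. It has $x+z\in\{0.02,0.04\}$ only when $x=z\in\{0.01,0.02,0.51,0.52\}$. The first two of these points have $|y|<\frac14$ and do not lie over $T_a$. The last two have $|y-\frac12|<\frac14$ and do not lie over $T_c$.
\end{proof}

Choose $\chi:\T^3\to[0,1]$ which is $1$ near $\Gamma$ and $0$ near $R_*$, which is independent of $x$ for $|y|\le20d$, and which is independent of $z$ for $|y-\frac12|\le20d$. To see that this is possible, observe that for $|y|\le0.005$ the set $R_*$ lies in $|z|\le0.005$, while $\Gamma$ lies in $z\in I_a$. A function of $z$ therefore works at those heights. A function of $x$ works near height $\frac12$, and we patch with a partition of unity in $y$. Put
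\[
D=\operatorname{supp}\chi,\qquad U=\operatorname{int}\{\chi=1\}.
\]

Choose $\lambda(y)\in[0,1]$ which vanishes exactly on $J_a\cup J_c$ and is $1$ at distance at least $2d$ from $\{0,\frac12\}$. Write $1-\lambda=\lambda_a+\lambda_c$, with $\lambda_a$ supported near $0$ and $\lambda_c$ near $\frac12$.

We may assume that both $f=\lambda$ and $f=1-\chi$ satisfy
\begin{equation}\label{tame}
|\partial^\alpha f|\le C_{\alpha,\theta}\,f^{1-\theta}\qquad\text{for all multi-indices $\alpha$ and all $\theta\in(0,1)$}.
\end{equation}
Indeed, replacing $f$ by $\exp(1-1/f)$ achieves this and keeps the other requirements. Our model field is
\[
\boldsymbol B=\chi\,(\lambda m+\lambda_a a+\lambda_c c)+(1-\chi)\,c.
\]
It is nowhere zero, lies in $O^+$, and equals $c$ outside $D$. It equals $a$ on $A$ and $c$ on $C$. Its upward motion stops at the heights in $J_a\cup J_c$.

The next lemma places a copy of $B$ in a thickening of any rose.

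\begin{lem}\label{thicken}
Let $R$ be the rose of a basis $(a',b',c')$ at $o$, with octants $O'^{\pm}$. For $0<\delta<1$ there is a diffeomorphism of $\T^3$ of the form
\[
S=o+g_1(\xi_1)a'+g_2(\xi_2)b'+g_3(\xi_3)c',\qquad g_j'>0,
\]
with the following properties.
\begin{itemize}
\item[(a)] $S(D)$ lies within distance $O(\delta)$ of $R$, and $S_*O^\pm=O'^{\pm}$.
\item[(b)] The field $S_*(B/g_3'(\xi_3))$ lies in $O'^+$ and equals $c'$ outside $S(D)$.
\item[(c)] $g_2(s)=\delta s$ for $|s|\le20d$, and $g_3(\xi_3)$ is within $\delta d$ of $\Z$ on $D\cap\{y\in J_a\}$.
\end{itemize}
\end{lem}

\begin{proof}
The $\xi$-coordinates of $o_*$ are $(0,0.1,0)$, and $R_*$ is the set of points sharing at least two of them. Since $D$ is compact and misses $R_*$, there is $\eta\in(0,0.01)$ such that each point of $D$ satisfies, modulo $1$, at least two of
\[
\xi_1\in[\eta,1-\eta],\qquad \xi_2\in[\eta-0.9,\,0.1-\eta],\qquad \xi_3\in[\eta,1-\eta].
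\]
Choose increasing diffeomorphisms $g_j$ of $\R$, with $g_j(s+1)=g_j(s)+1$, which on these three intervals are $\delta s$, $\delta s$ and $\delta ds$, respectively. At a point of $D$, two of the numbers $g_j(\xi_j)$ are within $\delta$ of $\Z$, so the image is near $R$. The derivative of $S$ is positive diagonal with respect to the two bases. This gives (a) and (b).

The set $D\cap\{y\in J_a\}$ is invariant under changing $\xi_1$. Taking $\xi_1=0$ shows that $\xi_3\in[\eta,1-\eta]$ on it, which gives (c).
\end{proof}

\section{The stopping and one-sided conditions}

Let $X$ be a vector field on $\T^2\times\R/\Z$ with $dt(X)>0$, where $t$ is the last coordinate. Following the lifted orbits from $t=0$ to $t=1$ gives a lift $F$ of a diffeomorphism of $\T^2$ isotopic to the identity. We write $\rho(X)=\rho(F)$. For $v=(p,q)\in\R^2\times\R$ with $q=t(v)>0$, put $[v]=p/q$. If $X$ has a closed orbit of homology class $v$, then $[v]\in\rho(X)$.

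A \term{chart} is a diffeomorphism $\varphi:\T^3\to\T^2\times\R/\Z$. Its action on homology is denoted by $L_\varphi\in GL_3(\Z)$.

\begin{defn*}
A chart $\varphi$ satisfies the \term{stopping condition} for $X$ if $\varphi^*X\parallel B$ on a neighborhood of $D$, and $\varphi^*X\in O^-$ outside $D$.
\end{defn*}

In this case $X$ has closed orbits of classes $L_\varphi a$ and $L_\varphi c$. The segment from $[L_\varphi a]$ to $[L_\varphi c]$ is called the \term{side} of $\varphi$.

\begin{defn*}
A finite family of charts satisfies the \term{one-sided condition} if the sets $\varphi(D)$ are pairwise disjoint and, for any two distinct members $\varphi,\tilde\varphi$,
\[
\varphi_*O^+\subset\tilde\varphi_*O^-\quad\text{at every point of }\varphi(D).
\]
\end{defn*}

Polygons will be convex with nonempty interior, and their vertices will be true corners. We say that $X$ \term{carries} the polygon $P$ if $dt(X)>0$ and there is a family of charts satisfying both conditions whose sides are the sides of $P$, each occurring once.

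\begin{lem}\label{polygon}
If $X$ carries $P$, then $\rho(X)=P$. For each chart $\varphi$ of the family and each $p\in P$, we have $dy(L_\varphi^{-1}(p,1))\le0$.
\end{lem}

\begin{proof}
The vertices of $P$ come from closed orbits, so $P\subset\rho(X)$ by convexity.

We have $dy(\varphi^*X)\le0$ wherever $y\in J_a$. On $D$ this is because $\lambda=0$, and outside $D$ it is because $\varphi^*X\in O^-$. Hence a lifted forward orbit of $\varphi^*X$ never crosses one of the slabs $y\in J_a+\Z$ upwards, and its height increases by at most $1$. A lift of $\varphi^{-1}$ is at bounded distance from $L_\varphi^{-1}$, so the inequality holds for every $p\in\rho(X)$.

This inequality defines a half-plane bounded by the line through the side of $\varphi$, and that half-plane contains $P$. Intersecting over all the sides gives $\rho(X)\subset P$.
\end{proof}

\begin{lem}\label{start}
Every nonempty compact convex set is a Hausdorff limit of polygons that are carried by vector fields.
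\end{lem}

\begin{proof}
Start from a polygon with rational vertices. Consider a side from $[v]$ to $[w]$, with $v,w\in\Z^3$ primitive. Let $\ell:\Z^3\to\Z$ be the surjective linear form that vanishes on $v,w$ and is negative over the interior of the polygon. Choose $e$ with $\ell(e)=1$, and set
\[
e_n=e+n\big(t(w)v+t(v)w\big).
\]
Then $[e_n]$ tends to the midpoint of the side from outside. Each of the pairs $v,e_n$ and $w,e_n$ extends to a basis of $\Z^3$. Adding such a vertex to every side, with $n$ large, gives a nearby polygon $P$ in which the two primitive vectors of each side extend to a basis.

Apply the same procedure to $P$. For each side $\sigma$ we now get a basis $(v_\sigma,e_\sigma,w_\sigma)$, with octants $O_\sigma^\pm$. If the points $[e_\sigma]$ are close enough to the midpoints, then they and the vertices of $P$ are the vertices of a larger polygon. By its convexity, $O_\sigma^-$ contains the cone over $P$ and every $O_\tau^+$ with $\tau\ne\sigma$.

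By general position, choose pairwise disjoint roses $R_\sigma$ for these bases. Using a partition of unity, take a field with values in $P\times\{1\}$ that is parallel to $w_\sigma$ near $R_\sigma$, and rescale it to equal $w_\sigma$ there. Take the maps $S_\sigma$ of Lemma \ref{thicken} with $\delta$ small, and on $S_\sigma(D)$ replace the field by the one in part (b). The resulting smooth field has $dt>0$, and it lies in $O_\sigma^-$ outside $S_\sigma(D)$. By part (a), the charts $S_\sigma$ satisfy both conditions.
\end{proof}

\section{Slow plugs}

Let $\A=\R/\Z\times I$ be an annulus with coordinates $(x,z)$, where $I$ is a bounded open interval. Let $\mathcal D$ be the group of its diffeomorphisms that are isotopic to the identity through an isotopy with compact support. Convergence of maps or fields on $\A$ will mean $C^\infty$ convergence with supports in a fixed compact set.

\begin{defn*}
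A \term{plug} over a bounded open interval $J$ is a nowhere zero field $Y$ on $\A\times J$, with $y\in J$, that equals $\partial_y$ outside a compact set lying over the middle third of $J$. It is \term{invariant} if it is unchanged by translations in $x$. If $dy(Y)>0$, its \term{holonomy} is the element of $\mathcal D$ obtained by following orbits from bottom to top.

A \term{speed} is a function $u:J\to(0,\infty)$. Let $\Theta(x,y,z)=(x+G(y),y,z)$, where $G'=1/u$. The \term{$r$-size} of $(Y,u)$ is
\[
\|u\|_{C^r}+\|u\,\Theta_*Y-\partial_x\|_{C^r}.
\]
\end{defn*}

The size does not depend on the additive constant in $G$. In components,
\begin{equation}\label{slow}
u\,\Theta_*Y=\big((Y^y+uY^x)\,\partial_x+uY^y\partial_y+uY^z\partial_z\big)\circ\Theta^{-1}.
\end{equation}

Plugs $Y_1,\dots,Y_k$ with speeds $u_i$ over disjoint intervals $J_i$ can be \term{stacked}. Fix cutoffs $\kappa_i$, compactly supported in $J_i$ and equal to $1$ near its middle third. Use the field that is $Y_i$ over $J_i$ and $\partial_y$ elsewhere, with the speed
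\begin{equation}\label{stack}
u=\sum\kappa_iu_i+\Big(1-\sum\kappa_i\Big)\varepsilon .
\end{equation}
Away from the middle thirds, $u\,\Theta_*Y-\partial_x=u\,\partial_y$. So if each $(Y_i,u_i)$ has $r$-size at most $\varepsilon$, the stack has $r$-size $O(\varepsilon)$, with a constant depending only on $r$ and the cutoffs.

\begin{lem}\label{invariant}
Let $Y$ be an invariant plug with $Y^y\ge0$, and with $Y^x>0$ wherever $Y^y=0$. Suppose that
\[
|\partial^\alpha Y^y|+|\partial^\alpha Y^z|\le C_{\alpha,\theta}(Y^y)^{1-\theta}
\]
for all $\alpha$ and all $\theta\in(0,1)$. For small constants $u>0$, the function $\Delta=Y^y+uY^x$ is positive, and the $r$-size of $(Y/\Delta,u)$ tends to $0$ with $u$.
\end{lem}

\begin{proof}
Near the zero set of $Y^y$ the function $Y^x$ has a positive lower bound, and elsewhere $Y^y$ has one. Hence $Y^y+u=O(\Delta)$ for small $u$. It follows that every derivative of $Y^y$, $Y^z$ or $\Delta$ is $O(\Delta^{1-\theta})$, uniformly in $u$.

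A derivative of order at most $r$ of $Y^y/\Delta$ or $Y^z/\Delta$ is a sum of products of at most $r+1$ factors, each of which is such a derivative divided by $\Delta$. So it is $O(u^{-(r+1)\theta})$. By \eqref{slow} and invariance, the size is $O(u^{1-(r+1)\theta})$. Take $\theta<1/(r+1)$.
\end{proof}

The next statement is a version for flows of the theorem of Berger, Gourmelon and Helfter that every diffeomorphism isotopic to the identity of a product with a circle is a total renormalization of a map close to the identity \cite{BGH}. The idea of proving it through a closed set of maps and its Lie algebra is theirs. We include a proof of the form we need.

\begin{prop}\label{universal}
Let $H\in\mathcal D$. For every $J$, $r$ and $\varepsilon>0$, there are a plug $Y$ over $J$, with $dy(Y)=1$ and holonomy $H$, and a speed $u$, such that $(Y,u)$ has $r$-size less than $\varepsilon$.
\end{prop}

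\begin{proof}
We may assume $I=(-1,1)$. Let $\mathcal G\subset\mathcal D$ be the set of maps $H$ for which the statement holds. It is closed under composition, by stacking inside the middle third of $J$.

It is also closed under limits. Suppose that $H_n\in\mathcal G$ and $H_n\to H$. Fix two intervals for stacking, and a small constant speed $u$ on the upper one. The straight-line isotopy shows that $HH_n^{-1}$ is the holonomy of a plug over that interval which tends to $\partial_y$ in $C^\infty$. Since $u$ is fixed, its size tends to $2u$. Fix a large $n$, and then realize $H_n$ with small size over the lower interval. The stack has holonomy $H$ and small size.

Let $\mathfrak g$ be the set of compactly supported fields on $\A$ whose flows lie in $\mathcal G$ for all real times. It is closed under limits, and it is a vector space by the Lie--Trotter product formula. It is preserved by the flows of its own elements, so by differentiation it is closed under brackets. We will show that it contains every compactly supported field.

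The time-one map of a field $V$ is the holonomy of the plug $\partial_y+k(y)V$, where $k$ is a fixed bump function of integral $1$. By \eqref{slow}, at a constant speed $u\le1$ this plug has size
\begin{equation}\label{cost}
O\big(u+u^{1-r}\|V\|_{C^r}\big),\qquad\text{and}\qquad O\big(u+u\|V\|_{C^r}\big)\ \text{ if $V$ is invariant}.
\end{equation}
So $\mathfrak g$ contains the invariant fields.

Let $V$ be invariant, let $T$ be a map in its flow, and let $f$ be a function on $\R/\Z$. Choose $\zeta<1$ with $V$ supported in $|z|<\zeta$, and a compactly supported $\kappa(z)$ equal to $1$ on $[-\zeta,\zeta]$. Let $\Phi_n$ and $\Pi_n$ be the time-one maps of
\[
-nz\,\kappa(z)\,\partial_z\qquad\text{and}\qquad e^{-n}sf(x)\kappa(z)\,\partial_z .
\]
If $|s|$ is small, then for every $n\ge1$ the map $\Phi_n^{-1}\Pi_n\Phi_n$ agrees near the support of $V$ with the shear $\sigma_s(x,z)=(x,z+sf(x))$. Therefore
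\[
\sigma_sT\sigma_s^{-1}=\Phi_n^{-1}\Pi_n\Phi_n\,T\,\Phi_n^{-1}\Pi_n^{-1}\Phi_n .
\]
Stack the seven factors over fixed intervals with speed $u=n^{-2}$. By \eqref{cost}, the size is $O(n^{-1}+n^{2r}e^{-n})$, which tends to $0$. Hence $(\sigma_s)_*V\in\mathfrak g$. Differentiating at $s=0$ gives $[f\partial_z,V]\in\mathfrak g$. Taking $V=q(z)\partial_z$ and $V=q(z)\partial_x$, we find that for every compactly supported $q$,
\[
fq'\,\partial_z\in\mathfrak g,\qquad fq'\,\partial_x-f'q\,\partial_z\in\mathfrak g .
\]
Given a compactly supported $p(z)$, choose $q$ with $q'(z)=z$ near the support of $p$. Then
\[
2fp\,\partial_z=[p\,\partial_z,\ fq'\partial_z]+f\cdot(zp)'\,\partial_z\in\mathfrak g .
\]
Since this holds for all $f$ and $p$, we also get $fq'\partial_x\in\mathfrak g$, and hence
\[
fp\,\partial_x=[p\,\partial_z,\ fq'\partial_x]\in\mathfrak g .
\]
Fourier expansion in $x$ now shows that $\mathfrak g$ contains all compactly supported fields. Every element of $\mathcal D$ is the time-one map of a time-dependent field, and so is a limit of products of flows of time-independent fields. Thus $\mathcal G=\mathcal D$.
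\end{proof}

\section{The construction}

In this section we restart the upward motion of $B$ at a very low speed. This creates closed orbits that wind many times around $A$ and then many times around $C$, and their rotation vector lies just outside the polygon. During the slow passage we also build two new copies of $B$, along $R_1$ and $R_2$.

\begin{prop}\label{open}
Suppose that $X$ carries $P$, and let $\sigma$ be a side of $P$. There are fields $X'$, arbitrarily close to $X$ in $C^\infty$, and points $p\notin P$, arbitrarily close to the midpoint of $\sigma$, such that $X'$ carries the polygon whose vertices are $p$ and the vertices of $P$.
\end{prop}

\begin{proof}
The first three steps concern only the model.

\medskip
\noindent\emph{Step 1: thickening the two roses.}
Apply Lemma \ref{thicken} to $R_1$ and $R_2$, obtaining maps $S_i$ and fields $B_i\in O_i^+$ equal to $m$ outside $S_i(D)$. Write $h=\delta d$ and $\Omega=S_1(D)\cup S_2(D)$. By Lemma \ref{position}, we can fix $\delta<1/60$ so small that:
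\begin{itemize}
\item $S_1(D)$ and $S_2(D)$ are disjoint subsets of $U$;
\item $S_2(D)$ misses $\{|y|\le5h,\ |z-\frac12|\le20h\}$;
\item $\Omega\cap\{|y|\le\frac14\}$ lies over the annulus $\A=\R/\Z\times\operatorname{int}I_a$;
\item every vertical segment $|y|\le\frac14$ that meets $\Omega\cap\{d\le|y|\le\frac14\}$ lies in $U$.
\end{itemize}
We also require the corresponding statements around height $\frac12$, with $x,z$ exchanged and the $a_2$-loop in place of the $a_1$-loop. Let $W$ be the smooth field equal to $B_i$ on $S_i(D)$ and to $m$ elsewhere.

\medskip
\noindent\emph{Step 2: the set where $W$ is horizontal.}
Consider the heights $|y|\le\frac14$. The map $S_1$ is given by
\[
x=0.52+g_1(\xi_1)+g_2(\xi_2),\qquad y=g_2(\xi_2)+g_3(\xi_3),\qquad z=\tfrac12-g_2(\xi_2).
\]
So $dy(B_1)=0$ exactly at the images of the points where $B\parallel a$. Those points lie in $D\cap\{y\in J_a\}$. By Lemma \ref{thicken}(c), their images lie in
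\[
Q_0=\{|y|\le2h,\ |z-\tfrac12|\le h\}.
\]
Likewise, $dy(B_2)$ vanishes only near height $\frac12$. Thus $dy(W)>0$ outside $Q_0$ at the heights we are considering. Put
\[
Q_1=\{|y|\le3h,\ |z-\tfrac12|\le2h\},\qquad Q_2=\{|y|\le4h,\ |z-\tfrac12|\le10h\}.
\]

The coordinate $\xi_1=g_1^{-1}(x+z-1.02)$ of the preimage under $S_1$ is, for each $z$, an increasing circle diffeomorphism in $x$. Interpolating linearly with $x$, we find $\Xi\in\mathcal D$ that preserves $z$ and equals $(\xi_1,z)$ for $|z-\frac12|\le20h$. We let $\Xi$ act at each height. In this range of $z$ we have $|\xi_2|\le20d$, where $B$ is unchanged by translations in $\xi_1$. So $\Xi_*B_1$ is invariant there, and its components are
\begin{equation}\label{components}
\Xi_*B_1=\frac{\chi}{g_3'}\,\partial_x+\Big(\frac{\delta\chi\lambda}{g_3'}+\chi\lambda+1-\chi\Big)\partial_y-\frac{\delta\chi\lambda}{g_3'}\,\partial_z ,
\end{equation}
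with the coefficients evaluated at the preimage.

Take a cutoff $\psi(y,z)$ equal to $1$ on $Q_2$ and supported in $\{|y|<5h,\ |z-\frac12|<20h\}$. Then
\[
Y_0=\psi\,\Xi_*W+(1-\psi)\,\partial_y
\]
is an invariant plug over $(-d/4,d/4)$. It satisfies the hypotheses of Lemma \ref{invariant}. Outside $Q_1$ this is clear, because $Y_0^y$ has a positive lower bound. On $Q_2$, formula \eqref{components} gives $Y_0^y\ge\max(\lambda,1-\chi)$, and shows that $Y_0^y$ and $Y_0^z$ are combinations of $\lambda$ and $1-\chi$ with smooth coefficients. The required estimates follow from \eqref{tame}. Where $Y_0^y=0$ we have $\chi=1$, so $Y_0^x>0$.

\medskip
\noindent\emph{Step 3: sliding $W$ into $A$ and $C$.}
Choose $\beta(y,z)\ge0$, positive on $Q_0$ and supported in the interior of $Q_1$. The fields $W+\beta m$ and $Y_0+\beta m$ have $dy>0$. Let $\mathsf F_{s,s'}$ and $\mathsf F^0_{s,s'}$ be their holonomies from height $s$ to height $s'$, for $s,s'\in[-\frac14,\frac14]$. By Step 1 these belong to $\mathcal D$. Define
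\[
H_-=\mathsf F^0_{0,-1/4}\circ\Xi\circ\mathsf F_{-1/4,0},\qquad
H_+=\mathsf F_{0,1/4}\circ\Xi^{-1}\circ\mathsf F^0_{1/4,0}.
\]
Let $Y_-$ and $Y_+$ be any plugs over $(-d,-d/2)$ and $(d/2,d)$ with $dy=1$ and with holonomies $H_-$ and $H_+$. For $|y|\le\frac14$, let $Y$ be the stack of $Y_-,Y_0,Y_+$, extended by $m$. For $|y-\frac12|\le\frac14$, define $Y$ in the same way, with $x,z$ exchanged and $B_2$ in place of $B_1$. Then $Y=m$ outside $A\cup C$.

We claim that there is a diffeomorphism $\Psi$ of $\T^3$, supported in $U$, with
\begin{equation}\label{conj}
\Psi_*W\parallel Y .
\end{equation}
Let $\mathsf F'$ denote the holonomy of $Y+\beta m$. For $|y|\le\frac14$, let $\Psi$ act on the torus at height $y$ by
\[
\Psi_y=\mathsf F'_{0,y}\circ\Xi\circ\mathsf F_{y,0}.
\]
It takes the oriented orbits of $W+\beta m$ to those of $Y+\beta m$.

On $Q_2$ the field $W+\beta m$ lies in $O_1^+$, where $|dz|\le dy$. So the orbit segment from a point of $Q_1$ to height $0$ stays in $Q_2$. On $Q_2$ we have $\Xi_*(W+\beta m)=Y+\beta m$. Hence $\Psi=\Xi$ on $Q_1$. In particular, $\Psi$ preserves $Q_1$ and \eqref{conj} holds there. Outside $Q_1$ it holds because $\beta=0$.

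By the choice of $H_\pm$,
\[
\Psi_y=\mathsf F_{y,-1/4}\quad\text{for }-\tfrac14\le y\le-d,\qquad\qquad
\Psi_y=\mathsf F_{y,1/4}\quad\text{for }d\le y\le\tfrac14 .
\]
At these heights $\Psi$ is supported in $U$, by the last item of Step 1. At heights $|y|\le d$ it is supported in $A\subset U$. Make the same construction for $|y-\frac12|\le\frac14$. On both sides of height $\pm\frac14$, the map $\Psi_y$ is the holonomy of $W$ from height $y$ to that height. So the two halves join smoothly, and the claim follows. Since $\Psi$ is the identity on $R_*$, it acts trivially on homology.

\medskip
\noindent\emph{Step 4: the perturbation.}
Fix $r$ and $\varepsilon>0$. By Proposition \ref{universal}, choose the plugs $Y_\pm$, together with speeds, to have $r$-size less than $\varepsilon$. By Lemma \ref{invariant}, the same can be arranged for $Y_0$ after multiplying it by a positive function, which does not affect \eqref{conj}. Add the trivial plug $\partial_y$ over $(d/4,d/2)$, with a constant speed $u_a\le\varepsilon/2$. Do the same in $C$, with a constant $u_c$. Formula \eqref{stack}, applied to these eight intervals, gives a positive function $u$ on the whole circle of heights.

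Define $G_a,G_c:\R\to\R$ by
\[
G_a'=\frac{\lambda_a}{\lambda+u},\qquad G_c'=\frac{\lambda_c}{\lambda+u},\qquad G_a(\tfrac14)=G_c(\tfrac14)=0 .
\]
Let $N_a,N_c$ be their increments over one period. The number $N_a$ depends continuously on $u_a$, does not depend on $u_c$, and tends to infinity as $u_a\to0$. The same holds with $a$ and $c$ exchanged. We can therefore make $N_a,N_c$ any two sufficiently large integers. Then
\[
\Theta(x,y,z)=(x+G_a(y),\ y,\ z+G_c(y))
\]
is a diffeomorphism of $\T^3$. On homology it fixes $a$ and $c$ and sends $m$ to $m+N_aa+N_cc$. It moves only $x$ for $|y|\le2d$, moves only $z$ for $|y-\frac12|\le2d$, and is the identity elsewhere. Hence it preserves $\chi$. Its derivative fixes $a$ and $c$ and sends $b$ to $b+G_a'a+G_c'c$, so
\begin{equation}\label{theta}
\Theta_*O^+\subset O^+,\qquad O^-\subset\Theta_*O^- .
\end{equation}

Consider the field
\[
V=(\lambda+u)\,\Theta_*Y-(\lambda m+\lambda_aa+\lambda_cc).
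\]
It equals $um$ outside $A\cup C$. It equals $u\,\Theta_*Y-a$ on $A$, and $u\,\Theta_*Y-c$ on $C$. By the estimate for stacks, $\|V\|_{C^r}=O(\varepsilon)$, uniformly in $N_a$ and $N_c$.

Let $\varphi$ be the chart whose side is $\sigma$, and write $\varphi^*X=\mu B$ near $D$, with $\mu>0$. Define $X'$ by
\[
\varphi^*X'=\varphi^*X+\mu\chi V .
\]
Since $\varphi$ and $\mu$ are fixed, $\|X'-X\|_{C^r}=O(\varepsilon)$. In particular, $dt(X')>0$ when $\varepsilon$ is small.

\medskip
\noindent\emph{Step 5: the new charts.}
Near $D$ we have
\[
(\varphi\Theta)^*X'\parallel\chi(\lambda+u)Y+(1-\chi)c.
\]
By \eqref{conj} and \eqref{theta}, the field $Z=(\varphi\Theta\Psi)^*X'$ therefore has these properties:
\begin{itemize}
\item on $U$, it is parallel to $W$;
\item on $D\setminus U$, it lies in the cone spanned by $m$ and $c$;
\item outside $D$, it lies in $O^-$.
\end{itemize}
It follows from \eqref{cones} that $Z\in O^+$ on $D$, and that $Z\in O_i^-$ outside $S_i(D)$. Also $Z\parallel B_i$ near $S_i(D)$.

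Put $X''=(\varphi\Theta)_*Z$. The two charts $\varphi_i=\varphi\Theta S_i$ satisfy the stopping condition for $X''$, by what we have just shown. Let $\tilde\varphi\ne\varphi$ be one of the old charts. Outside $\varphi(D)$ we have $X''=X$, and on $\varphi(D)$ we have
\[
X''\in(\varphi\Theta)_*O^+\subset\varphi_*O^+\subset\tilde\varphi_*O^- .
\]
So $\tilde\varphi$ also satisfies the stopping condition for $X''$.

Replace $\varphi$ by $\varphi_1$ and $\varphi_2$ in the family. The sets $\varphi_1(D)$ and $\varphi_2(D)$ are disjoint subsets of $\varphi(D)$. By \eqref{cones} and \eqref{theta}, at every point
\[
(\varphi_i)_*O^+\subset\varphi_*O^+,\qquad \varphi_*O^-\subset(\varphi_i)_*O^-,\qquad (\varphi_j)_*O^+\subset(\varphi_i)_*O^-\quad(j\ne i).
\]
Hence the new family satisfies the one-sided condition.

The diffeomorphism $\varphi\Theta\Psi\Theta^{-1}\varphi^{-1}$ takes $X''$ to $X'$ and acts trivially on homology. Composing all the charts with it gives a family that satisfies both conditions for $X'$ and has the same sides.

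It remains to locate these sides. Write $v=L_\varphi a$ and $w=L_\varphi c$, so that $\sigma$ joins $[v]$ to $[w]$. The sides of $\varphi_1$ and $\varphi_2$ join $[v]$ and $[w]$, respectively, to
\[
p=[L_\varphi m+N_av+N_cw].
\]
Since $dy(m+N_aa+N_cc)=1$, Lemma \ref{polygon} shows that $p$ lies strictly on the far side of the line through $\sigma$. Take $N_a=n\,t(w)$ and $N_c=n\,t(v)$. Then $p$ tends to the midpoint of $\sigma$ as $n\to\infty$. For large $n$, all vertices of $P$ remain corners of the convex hull of $P\cup\{p\}$, and $X'$ carries that polygon.
\end{proof}

\section{Proof of Theorem \ref{main}}

We can now iterate the construction.

\begin{thm*}
Let $E$ be an infinite closed subset of the circle, let $K_0\subset\R^2$ be a nonempty compact convex set, and let $\epsilon>0$. There is a $C^\infty$ diffeomorphism of $\T^2$, isotopic to the identity, with a lift $F$ such that
\begin{itemize}
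\item[(i)] $\rho(F)$ has interior and is within Hausdorff distance $\epsilon$ of $K_0$;
\item[(ii)] some homeomorphism from the circle to $\partial\rho(F)$ takes $E$ onto the set of extreme points of $\rho(F)$.
\end{itemize}
\end{thm*}

\begin{proof}
By Lemma \ref{start}, take a field $X_0$ carrying a polygon $P_0$ within $\epsilon/2$ of $K_0$. Rescale it so that $dt(X_0)\ge2$. Choose as many points of $E$ as $P_0$ has vertices, and match the arcs between them with the sides of $P_0$, in cyclic order.

Call an arc, and its side, \emph{final} if the interior of the arc misses $E$. We proceed in rounds, and in each round we treat the non-final arcs one at a time. Cut such an arc at a point of $E$ nearest to its midpoint; this is an interior point of the arc. Apply Proposition \ref{open} to its side, and match the two new arcs with the two new sides. Since $E$ is infinite, the process never ends.

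Let $X_k$ and $P_k$ be the field and polygon after the $k$-th application. We require that $\|X_k-X_{k-1}\|_{C^k}<2^{-k}$, that the new vertex be within $2^{-k-1}\epsilon$ of $P_{k-1}$, and that each new side have at most $2/3$ of the length of the side it replaces.

The fields $X_k$ converge in $C^\infty$ to a field $X$ with $dt(X)\ge1$. Their lifted return maps converge to the lifted return map $F$ of $X$, which covers a $C^\infty$ diffeomorphism isotopic to the identity. Let $K$ be the closure of the increasing union of the $P_k$. By Lemma \ref{polygon}, $\rho(X_k)=P_k$. Theorem \ref{MZ} gives first that $P_0\subset\rho(F)$, so that $\rho(F)$ has interior, and then that $\rho(F)=K$. This proves (i).

Every vertex of a polygon $P_k$ is a vertex of all the later ones, so it lies on $\partial K$. Each side therefore spans an arc of $\partial K$. For a final side, this arc is the side itself. Along an infinite strictly nested sequence, the arcs of $\partial K$ shrink to a point, because the lengths of the sides tend to $0$, and so do the angles they subtend at a fixed interior point of $P_0$.

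The matching arcs of the circle also shrink to a point. Suppose instead that their intersection is an arc $I$ of positive length. Its endpoints lie in $E$, and none of the cuts is made in its interior. The midpoints of the arcs tend to the midpoint of $I$. A point of $E$ in the interior of $I$ would eventually be nearer to these midpoints than any point outside the interior, so there is no such point. All late cuts are then made at endpoints of $I$. After at most two of them the arc equals $I$, which is final. This is a contradiction.

By K\"onig's lemma, the largest diameter of a non-final arc after round $n$ tends to $0$, both in the circle and in $\partial K$. Choose homeomorphisms from the circle to $\partial K$ that match the arcs of round $n$, and that are not changed on an arc once it is final. These maps and their inverses converge uniformly, so the limit $\omega$ is a homeomorphism. The complement of $E$ is the union of the interiors of the final arcs. Hence $\omega(E)$ is $\partial K$ with the interiors of the final sides removed.

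Interior points of final sides are not extreme. Conversely, let $q\in\partial K$ be a point that is not extreme, so that $q$ is interior to a segment $\tau\subset\partial K$. Follow a nested sequence of arcs containing $q$ through the rounds. If it never reaches a final arc, then one of its arcs is contained in $\tau$. The line through the corresponding side then supports $K$. But the construction places a new vertex strictly beyond this line, a contradiction.

So every such sequence reaches a final side. If $q$ were a vertex, it would be the common endpoint of two final sides. These form a corner, which is impossible inside $\tau$. Therefore $q$ is interior to a final side. The set of extreme points of $K$ is thus exactly $\omega(E)$, which proves (ii).
\end{proof}

\section{Acknowledgements}

Besides the debt to \cite{BGH} described above, we have used several older ideas. Thickening one-dimensional models to produce rotation sets goes back to Kwapisz \cite{K1,K2}, and was developed in \cite{BCH}. Plugs are due to Wilson \cite{Wi}. Making a sequence of models converge smoothly, by conjugating them and choosing very long periods, is in the spirit of Anosov and Katok \cite{AK}. Up to the order of their columns, $M_1$ and $M_2$ are the symmetric squares of the two classical Farey matrices.

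\end{document}
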